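\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{observation}[thr]{Observation}

\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{pr}[thr]{Problem}

\theoremstyle{remark}
\newtheorem{remr}[thr]{Remark}

\numberwithin{equation}{section}

\def\psd{\operatorname{PSD\, rank}}
\def\xc{\operatorname{xc}}
\def\sxc{\operatorname{sxc}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Ball{\mathbb{B}}
\def\e{\mathbf{e}}
\def\eps{\varepsilon}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}

\begin{document}

\title[Inapproximability of extension complexity]{Optimal inapproximability of linear and \\ semidefinite extension complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polytope given by its $N$ vertices. The semidefinite extension complexity of $P$ is the least $k$ such that $P$ is a projection of a slice of the cone of $k\times k$ PSD matrices, and it never exceeds $N$. We prove that, unless $\mathrm{P}=\mathrm{NP}$, no efficient algorithm guarantees an essentially better estimate. For every $\eps>0$, it is NP-hard to tell the polytopes that have a linear formulation of size $N^{\eps}$ from those that have no semidefinite formulation of size $N^{1-\eps}$, even an approximate one.
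\end{abstract}

\maketitle

\section{Introduction}

Let $Q\subset\R^D$ be a convex set. A \textit{semidefinite formulation} of size $k$ represents $Q$ as an affine image of the intersection of an affine subspace with the cone of $k\times k$ real PSD matrices. The formulation is \textit{linear} if the subspace consists of diagonal matrices. The smallest sizes of such formulations are the \textit{semidefinite extension complexity} $\sxc(Q)$ and the \textit{linear extension complexity} $\xc(Q)$. They measure the shortest semidefinite and linear programs that express optimization over $Q$. For a polytope, these numbers equal the PSD rank and the nonnegative rank of the slack matrix~\cite{Yan,FMPTdW,GPT}, and this is the main reason for the interest in both ranks. Strong lower bounds on $\sxc$ are now known for several particular families. We mention the work of Lee, Raghavendra, and Steurer~\cite{LRS} on the cut polytope, and the recent preprints on the matching polytope~\cite{OAI} and on constraint satisfaction~\cite{KL}.

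This paper asks how well one can estimate the size of the best formulation of an arbitrary given polytope.

\begin{pr}\label{prob1} (EXTENSION COMPLEXITY.) Given the vertices of a rational polytope $P$, or the inequalities defining it, estimate $\sxc(P)$ and $\xc(P)$.
\end{pr}

If $N$ vertices or $N$ inequalities are given, then $\sxc(P)\leqslant\xc(P)\leqslant N$. So the answer `$N$' is always correct within a factor of $N$.

The closest earlier results concern matrices. Vavasis~\cite{Vav} proved that the nonnegative rank is NP-hard. Shitov showed that the PSD rank~\cite{Shi} and the nonnegative rank~\cite{ShiU} are complete for $\exists\R$, the class of problems reducible to the existential theory of the reals. These theorems deal with general nonnegative matrices rather than slack matrices, and they separate the value $k$ from the value $k+1$. Thus they leave open the possibility of a good approximation algorithm for Problem~\ref{prob1}. Strong inapproximability is known for the biclique cover and partition numbers~\cite{CHHK}, which are combinatorial relatives of the nonnegative rank. We are not aware of an earlier result of this kind for extension complexity.

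We determine the approximability of Problem~\ref{prob1} up to a factor of $N^\eps$. Unless $\mathrm{P}=\mathrm{NP}$, the exponent in the trivial factor $N$ cannot be lowered, either for linear or for semidefinite formulations.

\section{Hardness of approximation}

We say that an algorithm \textit{approximates} a quantity $z$ \textit{within a factor} $r$ if its output always lies between $z$ and $rz$. It is \textit{NP-hard to distinguish} case (ii) from case (i) if a deterministic polynomial-time reduction sends satisfiable Boolean formulas to instances of type (ii) and unsatisfiable ones to instances of type (i). We write $\Ball$ for the unit ball of the $\ell_1$ norm. Our main result is the following.

\begin{thr}\label{thrmain}
For every $\eps\in(0,1/2)$, there is $\eta>0$ with the following property. Given the $N$ vertices of a rational polytope $P\subset\Ball\subset\R^D$ with $D\leqslant N^\eps$, it is NP-hard to distinguish case \textup{(ii)} from case \textup{(i)}, where

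\textup{(i)} $\xc(P)\leqslant N^{\eps}$;

\textup{(ii)} no set $Q$ satisfying $P\subset Q\subset P+\eta\Ball$ has a semidefinite formulation of size at most $N^{1-\eps}$.
\end{thr}

The accuracy $\eta$ does not depend on $P$, so the hardness is not caused by a demand for high numerical precision.

\begin{cor}\label{cormain}
Let $\eps>0$, and assume $\mathrm{P}\neq\mathrm{NP}$. Then no polynomial-time algorithm approximates $\sxc(P)$ or $\xc(P)$ within a factor $N^{1-\eps}$. This holds for polytopes given by $N$ vertices and for polytopes given by $N$ inequalities.
\end{cor}

In particular, consider any polynomial-time procedure that rewrites every bounded system of $N$ linear inequalities as an equivalent semidefinite formulation. Unless $\mathrm{P}=\mathrm{NP}$, there are inputs on which its output has size above $N^{1-\eps}$, although a linear formulation of size $N^\eps$ exists.

To prove Theorem~\ref{thrmain}, we assign to a graph $G$ a polytope whose linear and semidefinite extension complexities are both governed by the independence number $\alpha(G)$. Section~3 collects the known results that we use. Section~4 gives a lower bound on PSD rank that is sharp up to logarithmic factors; any fixed loss in its exponent would reappear in Theorem~\ref{thrmain}. Section~5 gives an upper bound on nonnegative rank, based on hashing. The polytope is constructed in Section~6. In Section~7, we complete the proof, treat $0/1$ polytopes, and compare Problem~\ref{prob1} with its matrix version.

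\section{Auxiliary results}

We write $M(i|j)$ for the entries of a matrix $M$. Its \textit{PSD rank} is the least $k$ such that $M(i|j)=\tr(A_iB_j)$ with $k\times k$ real PSD matrices $A_i,B_j$. Logarithms are binary, and $\E$ denotes the average over a finite set. The first two lemmas are forms of the factorization theorems of~\cite{Yan,FMPTdW,GPT}.

\begin{lem}\label{lemsdp}
Assume that $Q$ has a semidefinite formulation of size $k$. If $p_i$ are points of $Q$, and $\ell_j$ are affine functions nonnegative on $Q$, then the matrix $(\ell_j(p_i))$ has PSD rank at most $k+1$.
\end{lem}

\begin{proof}
Let $Q=\psi(\mathcal{K})$, where $\mathcal{K}$ is a slice of the PSD cone and $\psi$ is affine. Passing to the smallest face of the cone that contains $\mathcal{K}$, we can assume that $\mathcal{K}$ contains a positive definite matrix. By semidefinite duality, there are a PSD matrix $B_j$ and a number $c_j\geqslant0$ such that $\ell_j(\psi(X))=\tr(XB_j)+c_j$ on $\mathcal{K}$. Choosing $X_i\in\mathcal{K}$ with $\psi(X_i)=p_i$, we get the factors $X_i\oplus1$ and $B_j\oplus c_j$.
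\end{proof}

\begin{lem}\label{lemlp}
Let $P$ be a polytope of positive dimension, and let $h_1,\ldots,h_k$ be nonnegative functions on its vertex set. Assume that every affine function nonnegative on $P$ agrees on the vertices with a nonnegative combination of the $h_i$'s. Then $\xc(P)\leqslant k$.
\end{lem}

\begin{proof}
The slack matrix of $P$ has nonnegative rank at most $k$, so the theorem of Yannakakis~\cite{Yan} applies.
\end{proof}

Our reduction starts from the theorem of H\aa stad~\cite{Has}, in the deterministic form due to Zuckerman~\cite{Zuc}.

\begin{thr}\label{thrHZ}
For every $\gamma\in(0,1/2)$, it is NP-hard to distinguish the $n$-vertex graphs with $\alpha(G)\geqslant n^{1-\gamma}$ from those with $\alpha(G)\leqslant n^{\gamma}$.
\end{thr}

We call a function on $\{-1,1\}^t$ \textit{$d$-sos} if it is a sum of squares of polynomials of degree at most $d$. These functions form a closed convex cone, because the cone is generated by the compact set of squares with average one. The next result is due to Grigoriev~\cite{Gri} and Laurent~\cite{Lau}.

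\begin{thr}\label{thrGL}
Let $d\geqslant1$ and $t=2d+1$. The function
$$f(z)=\frac{(z_1+\ldots+z_t)^2-1}{4}=\#\{(i,j):\,i<j,\ z_i=z_j\}-d^2$$
is nonnegative on $\{-1,1\}^t$, but it is not $d$-sos.
\end{thr}

\section{A sharp lower bound for PSD rank}

Let $\Omega$ be a finite set, and let $\cT$ be a non-empty family of $t$-tuples, each consisting of distinct elements of $\Omega$. For $\tau\in\cT$ and $g\in\{-1,1\}^\Omega$, we write $g(\tau)=(g(\tau_1),\ldots,g(\tau_t))$.

\begin{thr}\label{thrlift}
Assume that $F:\{-1,1\}^t\to[0,1]$ is not $d$-sos. Let $L\geqslant2$, and assume that any $d+1$ distinct elements of $\Omega$ occur together in at most $|\cT|/L$ tuples of $\cT$. Then the matrix $M(\tau|g)=F(g(\tau))$ satisfies
$$\psd(M)\geqslant\frac{cL}{(\log L)^{d+1}},$$
where $c>0$ depends only on $F$ and $d$.
\end{thr}

Matrices of this type were studied in~\cite{LRS}, and we follow the plan of that paper: we test a factorization against a separating functional, pass to a matrix polynomial of low degree, and use the fact that a monomial rarely meets a random tuple in many places. For the family of all tuples in an $n$-element set and a fixed $F$, the bound of~\cite{LRS} has order $(n/\log n)^{d/2}$. The bound of~\cite{KL} has a much better dependence on $t$ but a smaller exponent. We need the full exponent $d+1$. It comes from Step~1 below, which is a variant of the rescalings in~\cite{BDP} and~\cite{PSD}.

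\begin{proof}
Put $k=\psd(M)\geqslant1$, and write $M(\tau|g)=\tr(A_\tau B_g)$ with $k\times k$ PSD matrices. We can assume $k\leqslant L$. Separating $F$ from the cone of $d$-sos functions, we find $\Phi:\{-1,1\}^t\to[-1,1]$ and $\beta>0$ such that
\begin{equation}\label{eqsep}
\E(\Phi F)=-\beta,\qquad \E(\Phi h^2)\geqslant0\ \mbox{ whenever }\deg h\leqslant d.
\end{equation}

\textit{Step 1.} Let us show that we can assume
\begin{equation}\label{eqnorm}
\tr A_\tau\leqslant2k,\qquad \E_\tau A_\tau\preceq2I_k,\qquad \tr B_g\leqslant1.
\end{equation}
The matrix $\E_\tau A_\tau$ is non-singular, since otherwise we could restrict the factorization to its range and decrease $k$. Let $A$ have the largest determinant in the convex hull of the $A_\tau$'s. The derivative of $\log\det$ at $A$ in the direction $A_\tau-A$ is not positive, which means that $\tr(A^{-1}A_\tau)\leqslant k$. We put $C=(A+\E_\tau A_\tau)/2$ and apply the transformation
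$$A_\tau\to C^{-1/2}A_\tau C^{-1/2},\qquad B_g\to C^{1/2}B_gC^{1/2},$$
after which $C=I_k$. Now both $A$ and $\E_\tau A_\tau$ are at most $2I_k$, and hence $\tr A_\tau\leqslant2\tr(A^{-1}A_\tau)\leqslant2k$. Finally, $\tr B_g=\tr(CB_g)$ is a convex combination of entries of $M$, so it does not exceed one.

\textit{Step 2.} Consider the symmetric matrix
$$T(g)=\E_\tau\,\Phi(g(\tau))A_\tau.$$
Its entries are polynomials in $g$ of degree at most $t$, and $-2I_k\preceq T(g)\preceq2I_k$ by~\eqref{eqnorm}. Let $\lambda(g)$ be the least nonnegative number such that $T(g)\succeq-\lambda(g)I_k$. For every $\tau$, the vector $g(\tau)$ is uniformly distributed, so $\E_g\tr(T(g)B_g)=-\beta$. Since $\tr B_g\leqslant1$, we get
\begin{equation}\label{eqlambda}
\E_g\lambda(g)\geqslant\beta.
\end{equation}

\textit{Step 3.} For a matrix function $H$ of $g$, we write $\|H\|^2=\E_g\tr(H^\top H)$. We claim that, if the entries of a $k\times k$ matrix $H$ have degree at most $r$, then
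\begin{equation}\label{eqlow}
\E_g\tr(H^\top TH)\geqslant-\theta\|H\|^2,\qquad\mbox{where }\ \theta=4\sqrt{kr^{d+1}/L}.
\end{equation}
We expand $H=\sum_Z H_Z\prod_{\omega\in Z}g(\omega)$, where $Z$ runs over the subsets of $\Omega$ of size at most $r$. For a tuple $\tau$, let $H'_\tau$ be the sum of those terms in which $Z$ contains at most $d$ elements of $\tau$, and put $H''_\tau=H-H'_\tau$. We denote by $X_\tau,X'_\tau,X''_\tau$ the products of $A_\tau^{1/2}$ with $H,H'_\tau,H''_\tau$, respectively.

If we fix the values of $g$ outside $\tau$, every entry of $X'_\tau$ becomes a polynomial in $g(\tau)$ of degree at most $d$. By~\eqref{eqsep}, we have $\E_g\Phi(g(\tau))\tr(X_\tau'^{\top}X'_\tau)\geqslant0$. Further,
$$\tr(X_\tau^\top X_\tau)-\tr(X_\tau'^{\top}X'_\tau)=\tr\left(X_\tau''^{\top}(X_\tau+X'_\tau)\right),$$
and $\|X'_\tau\|\leqslant\|X_\tau\|$ because the monomials are orthonormal. Using $|\Phi|\leqslant1$ and applying the Cauchy--Schwarz inequality twice, we get
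$$\E_g\tr(H^\top TH)=\E_\tau\E_g\Phi(g(\tau))\tr(X_\tau^\top X_\tau)\geqslant-2\sqrt{\E_\tau\|X_\tau\|^2}\,\sqrt{\E_\tau\|X''_\tau\|^2}.$$
The second inequality in~\eqref{eqnorm} gives $\E_\tau\|X_\tau\|^2\leqslant2\|H\|^2$. Every $Z$ has at most $r^{d+1}$ subsets of size $d+1$, so it appears in $H''_\tau$ for at most an $r^{d+1}/L$ fraction of the tuples. Therefore, the first inequality in~\eqref{eqnorm} gives
$$\E_\tau\|X''_\tau\|^2\leqslant2k\,\E_\tau\|H''_\tau\|^2\leqslant\frac{2kr^{d+1}}{L}\|H\|^2,$$
and~\eqref{eqlow} follows.

\textit{Step 4.} The matrix $R=2I_k-T$ is PSD for every $g$. The number $m_j=\E_g\tr(R^j)/k$ is the $j$th moment of a nonnegative random variable, namely, of a random eigenvalue of $R(g)$. For a positive integer $p$, we apply~\eqref{eqlow} with $H=R^p$ and $r=pt$, and we get $m_{2p+1}\leqslant(2+\theta)m_{2p}$. Since $m_{2p+1}\geqslant m_{2p}^{1+1/(2p)}$, this implies $m_{2p}\leqslant(2+\theta)^{2p}$. The number $2+\lambda(g)$ is either $2$ or an eigenvalue of $R(g)$, so~\eqref{eqlambda} and Jensen's inequality give
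$$(2+\beta)^{2p}\leqslant\E_g(2+\lambda(g))^{2p}\leqslant2^{2p}+km_{2p}\leqslant2k(2+\theta)^{2p}.$$

\textit{Step 5.} Choose $a>0$ with $2^{1/a}\leqslant(2+\beta)/(2+\beta/2)$, and take $p=\lceil a\log L\rceil$. Since $2k\leqslant L^2$, we have $(2k)^{1/(2p)}\leqslant2^{1/a}$, and Step~4 shows that $\theta\geqslant\beta/2$. By the definition of $\theta$, this means that $k\geqslant\beta^2L/\left(64(pt)^{d+1}\right)$.
\end{proof}

\begin{remr}
Let $\cT$ consist of the graphs of all polynomials of degree at most $d$ on $t>d$ fixed points of a finite field. Then we can take $L=|\cT|$, which is the number of rows of $M$. So Theorem~\ref{thrlift} is sharp up to the logarithmic factor.
\end{remr}

\section{An upper bound for nonnegative rank}

Let $V=\{1,\ldots,n\}$ with $n\geqslant2$. Let $\Pi$ be a set of $s$ \textit{positions}, and let $\cS$ be a family of $J$ subsets of $\Pi$, each of size at most $b$, where $b\geqslant 2$. We regard $s,J,b$ as constants. The elements of $V^\Pi$ are called \textit{words}, and $w_S$ is the restriction of a word $w$ to $S$.

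\begin{defn}\label{defadm}
Let $\alpha\geqslant1$. A nonnegative function $h$ on $V^\Pi$ is \textit{$\alpha$-narrow} if
\begin{equation}\label{eqadm}
h(w)=\sum_{\pi\in\Pi}a_\pi(w_\pi)+\sum_{S\in\cS}a_S(w_S)-\delta,
\end{equation}
where the functions $a_\pi,a_S$ and the number $\delta$ are nonnegative, and each of the sets $U_\pi=\{v\in V:a_\pi(v)<\delta\}$ has at most $\alpha$ elements.
\end{defn}

The nonnegativity of~\eqref{eqadm} is evident outside the small box $\prod U_\pi$. This box depends on $h$, and we use hashing to handle all boxes at once. Hashing modulo a small integer goes back to~\cite{FKS}, and perfect hash families were used to build linear formulations in~\cite{KPT}. The additional point here is an exact correction for the words that collide with a word of the box.

\begin{lem}\label{lemhash}
There is a family of $O\left(n^b(\alpha^2\log n)^{s+1}\right)$ nonnegative functions on $V^\Pi$ whose conical hull contains every $\alpha$-narrow function.
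\end{lem}

\begin{proof}
Put $m_0=7+\lceil s\alpha^2\log n\rceil$. For $m\leqslant m_0$, an \textit{$m$-class} is a non-empty set that consists of all words with prescribed residues modulo $m$ at every position. Our family consists of the indicators of the sets $\{w\in W: w_S=u\}$, where $W$ is an $m$-class with $m\leqslant m_0$, the set $S$ is a singleton or a member of $\cS$, and $u\in V^S$. There are at most $m_0^{s+1}(s+J)n^b$ of them. Let $h$ be as in~\eqref{eqadm}.

\textit{Step 1.} Multiply together the differences $u-v$ over all $\pi$ and all $u>v$ in $U_\pi$. The product is at most $n^{s\alpha^2}<2^{m_0}$. The least common multiple of $1,\ldots,m_0$ is at least $2^{m_0}$ because $m_0\geqslant7$, see~\cite{Nair}. So some $m\leqslant m_0$ does not divide the product, and then the elements of each $U_\pi$ are distinct modulo $m$.

The $m$-classes partition $V^\Pi$. So it suffices to fix an $m$-class $W$ and to write the restriction of $h$ to $W$ as a sum of nonnegative functions, each depending on a single $w_\pi$ or on a single $w_S$.

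\textit{Step 2.} We choose $w'\in W$ so that $w'_\pi\in U_\pi$ whenever $U_\pi$ has an element with the residue prescribed at $\pi$. Such an element is unique by Step~1. Hence, for all $w\in W$,
\begin{equation}\label{eqfar}
w_\pi\neq w'_\pi\quad\mbox{implies}\quad a_\pi(w_\pi)\geqslant\delta.
\end{equation}
Since $h(w')\geqslant0$, we can split $\delta=\sum_\pi\delta_\pi+\sum_S\delta_S$ so that
$$0\leqslant\delta_\pi\leqslant a_\pi(w'_\pi),\qquad 0\leqslant\delta_S\leqslant a_S(w'_S).$$

\textit{Step 3.} For $w\in W$, let $\Delta_\pi$ equal one if $w_\pi\neq w'_\pi$ and zero otherwise. We define
$$h_\pi=a_\pi(w_\pi)-\delta_\pi-\Delta_\pi\sum_{S\ni\pi}\delta_S,\qquad
h_S=a_S(w_S)-\delta_S+\delta_S\sum_{\pi\in S}\Delta_\pi.$$
These functions depend only on $w_\pi$ and on $w_S$, respectively, and they add up to $h$. If $\Delta_\pi=0$, then $h_\pi=a_\pi(w'_\pi)-\delta_\pi\geqslant0$. If $\Delta_\pi=1$, then $h_\pi\geqslant a_\pi(w_\pi)-\delta\geqslant0$ by~\eqref{eqfar}. Similarly, if $w_S=w'_S$, then $h_S=a_S(w'_S)-\delta_S\geqslant0$, and otherwise $h_S\geqslant a_S(w_S)\geqslant0$.
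\end{proof}

\section{Polytopes and independent sets}

We fix positive integers $d,q$ and put $t=2d+1$. All constants in this section depend on $d$ and $q$ only. The positions are the sequences in $\Pi=\{1,\ldots,t\}^q$, and $\Pi_i$ is the set of sequences in which $i$ occurs. The family $\cS$ consists of the sets $S_{ij}=\Pi_i\cup\Pi_j$ with $i<j$. In the notation of Section~5, we can take
$$s=t^q,\qquad J=t(t-1)/2,\qquad b=2qt^{q-1}.$$
The reason for this choice is that two of the $\Pi_i$'s cover at most a $2q/t$ fraction of the positions, while any $d+1$ of them miss exactly $d^q\leqslant2^{-q}s$ positions.

Let $G$ be a graph on $V=\{1,\ldots,n\}$ with $n\geqslant 2$, and let $\alpha=\alpha(G)$. We denote by $Y$ the set of pairs $(S,u)$ with $S\in\cS$ and $u\in V^S$, so that $|Y|\leqslant Jn^b$. Our ambient space has coordinates $(x,y)\in\R^{\Pi\times V}\times\R^Y$, and $\e$ stands for its unit vectors. For a word $w$, we set
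$$x(w)=\sum_{\pi\in\Pi}\e_{\pi,w_\pi},\qquad y(w)=\sum_{S\in\cS}\e_{S,w_S}.$$

\begin{defn}\label{defP}
Put $K=sJ$. The polytope $P(G)$ is the convex hull of

(1) the points $\left(x(w)/s,\ y(w)\right)$ for all words $w$;

(2) the points $\left(\e_{\pi,v},\ 0\right)$ for all $\pi\in\Pi$ and $v\in V$;

(3) the points $\left((\e_{\pi,u}+\e_{\pi,v})/2,\ K\e_\rho\right)$ for all $\pi\in\Pi$, edges $uv$ of $G$, and $\rho\in Y$.
\end{defn}

There are $n^s$ points of type (1) and $O(n^{b+2})$ other points, and the list can be produced in polynomial time.

\begin{observation}\label{obsvert}
All the points in Definition~\ref{defP} are vertices of $P(G)$.
\end{observation}

\begin{proof}
The coordinates are nonnegative on $P(G)$, so setting some of them to zero defines a face. The listed points whose $x$-part is supported in the support of $x(w)$ are the point of $w$ and $s$ points of type (2). For an edge $uv$, those whose $x$-part is supported in $\{(\pi,u),(\pi,v)\}$ are two points of type (2) and $|Y|$ points of type (3). Each of these collections is affinely independent, and every listed point belongs to one of them.
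\end{proof}

\begin{lem}\label{lemupper}
We have $\xc(P(G))=O\left(n^{b+2}(\alpha^2\log n)^{s+1}\right)$.
\end{lem}

\begin{proof}
Let $\ell$ be an affine function nonnegative on $P(G)$. The $x$-coordinates sum to one on $P(G)$, so we can write
$$\ell=\sum_{\pi,v}\sigma_{\pi,v}x_{\pi,v}+\sum_{\rho\in Y}\varphi_\rho y_\rho.$$
Let $\mu$ be the least nonnegative number such that $\varphi_\rho\geqslant-\mu$ for all $\rho$. The value of $\ell$ at the point of a word $w$ has the form~\eqref{eqadm} with
$$a_\pi(v)=\sigma_{\pi,v}/s,\qquad a_S(u)=\varphi_{S,u}+\mu,\qquad\delta=J\mu.$$
We have $a_S\geqslant0$ by the choice of $\mu$, and $a_\pi\geqslant0$ because of the points of type (2). For any edge $uv$, we have $(\sigma_{\pi,u}+\sigma_{\pi,v})/2\geqslant K\mu$. This is clear if $\mu=0$, and otherwise it follows from the point of type (3) with $\varphi_\rho=-\mu$. In other words,
\begin{equation}\label{eqedge}
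a_\pi(u)+a_\pi(v)\geqslant2\delta\quad\mbox{for every edge }uv.
\end{equation}
So every $U_\pi$ is an independent set, and $\ell$ is $\alpha$-narrow on the points of type (1).

We take the functions of Lemma~\ref{lemhash}, extend them by zero to the points of types (2) and (3), and add the indicator of each of these $O(n^{b+2})$ points. The resulting family satisfies the assumption of Lemma~\ref{lemlp}.
\end{proof}

Now we show that a large independent set makes $P(G)$ hard. Let $\Omega$ be the set of pairs $(i,u)$ with $i\in\{1,\ldots,t\}$ and $u\in V^{\Pi_i}$. A word $w$ defines the tuple
$$\tau(w)=\left((1,w_{\Pi_1}),\ldots,(t,w_{\Pi_t})\right).$$
For $g\in\{-1,1\}^\Omega$, we denote by $\psi_g(y)$ the sum of those coordinates $y_{S_{ij},u}$ for which $g(i,u_{\Pi_i})=g(j,u_{\Pi_j})$. If $f$ is the function of Theorem~\ref{thrGL}, then
\begin{equation}\label{eqpsi}
\psi_g(y(w))-d^2=f(g(\tau(w)))\geqslant0\quad\mbox{for every word }w.
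\end{equation}
Since the cone of $d$-sos functions is closed, we can fix $\xi>0$ such that $f+\xi$ is not $d$-sos.

\begin{lem}\label{lempattern}
Let $U\subset V$ have $\alpha\geqslant2$ elements. The matrix with entries $f(g(\tau(w)))+\xi$, where $w\in U^\Pi$ and $g\in\{-1,1\}^\Omega$, has PSD rank at least $c\,\alpha^{s-d^q}/(\log n)^{d+1}$ for a constant $c>0$.
\end{lem}

\begin{proof}
Distinct words define distinct tuples. If $d+1$ given elements of $\Omega$ occur in $\tau(w)$, then they have distinct first components, and they determine $w$ at $s-d^q$ positions. So the family of tuples $\tau(w)$ with $w\in U^\Pi$ satisfies the assumption of Theorem~\ref{thrlift} with $L=\alpha^{s-d^q}$. We apply that theorem to a positive multiple of $f+\xi$ and note that $\log L\leqslant s\log n$.
\end{proof}

\begin{lem}\label{lemlower}
Let $\alpha\geqslant2$ and $\eta_0=\xi/(2K)$. If $P(G)\subset Q\subset P(G)+\eta_0\Ball$, then every semidefinite formulation of $Q$ has size at least $c\,\alpha^{s-d^q}/(\log n)^{d+1}-1$.
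\end{lem}

\begin{proof}
Let $U$ be an independent set of size $\alpha$. We consider the linear functions
$$\ell_g(x,y)=2K\sum_{\pi\in\Pi}\sum_{v\notin U}x_{\pi,v}+\psi_g(y)-\frac{d^2}{J}\sum_{\rho\in Y}y_\rho.$$
By~\eqref{eqpsi}, the value of $\ell_g$ at the point of a word $w$ is at least $f(g(\tau(w)))$, with equality when $w\in U^\Pi$. The values at the points of type (2) are clearly nonnegative. Every edge has an end outside $U$, and $d^2\leqslant J$, so the value at a point of type (3) is at least $K-Kd^2/J\geqslant0$. Thus $\ell_g$ is nonnegative on $P(G)$.

The coefficients of $\ell_g$ do not exceed $2K$ in absolute value, so $\ell_g+\xi$ is nonnegative on $Q$. The values of these functions at the points of the words in $U^\Pi$ form the matrix of Lemma~\ref{lempattern}, and it remains to apply Lemma~\ref{lemsdp}.
\end{proof}

\section{The main result}

It remains to choose the parameters.

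\begin{proof}[Proof of Theorem~\ref{thrmain}]
We take $q$ with $2^{-q}\leqslant\eps/4$. Since $b/s=2q/t$, we can then take $d$ so large that $b+2\leqslant\eps s/4$. Let $G$ be an instance of Theorem~\ref{thrHZ} with $\gamma=\eps/8$. Graphs of bounded size can be handled directly, so we assume that $n$ is sufficiently large.

The reduction outputs $P=P(G)/(K+1)$, which lies in $\Ball$, and we put $\eta=\eta_0/(K+1)$. By Observation~\ref{obsvert}, the number of vertices satisfies $n^s\leqslant N\leqslant2n^s$. The dimension of the ambient space is $O(n^b)$, which is less than $n^{\eps s}$.

Assume $\alpha\leqslant n^\gamma$. Since $b+2+2\gamma(s+1)\leqslant3\eps s/4$, Lemma~\ref{lemupper} gives
$$\xc(P)\leqslant n^{\eps s}\leqslant N^\eps,$$
and we are in case (i).

Assume $\alpha\geqslant n^{1-\gamma}$. Since $(1-\gamma)(s-d^q)\geqslant(1-3\eps/8)s$, Lemma~\ref{lemlower} shows that every semidefinite formulation of a set between $P$ and $P+\eta\Ball$ has size at least
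$$n^{(1-\eps/2)s}>N^{1-\eps},$$
and we are in case (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cormain}]
We can assume $\eps<1$ and apply Theorem~\ref{thrmain} with $\eps/2$. An approximation of $\sxc(P)$ or $\xc(P)$ within a factor $N^{1-\eps}$ is at most $N^{1-\eps/2}$ in case (i), and it exceeds this number in case (ii). This settles the statement for vertices.

For inequalities, we translate the average of the vertices to the origin and take the polar of $P$ in its linear span. This polytope is defined by $N$ inequalities, which can be written in a rational basis of the span in polynomial time. Its slack matrix is the transpose of that of $P$, so it has the same values of $\xc$ and $\sxc$, see~\cite{Yan,GPT}.
\end{proof}

The polytopes of combinatorial optimization usually have their vertices in $\{0,1\}^D$. Our method applies to them as well, although we do not claim that the exponent is optimal in this case.

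\begin{thr}\label{thr01}
Let $P$ be given as the convex hull of $N$ points of $\{0,1\}^D$. Unless $\mathrm{P}=\mathrm{NP}$, neither $\sxc(P)$ nor $\xc(P)$ can be approximated in polynomial time within a factor $N^{1/26}$, or within any fixed power of $D$.
\end{thr}

\begin{proof}
We keep the notation of Section~6 and split the coordinates into the blocks $x_\pi\in\R^V$ and $y_S\in\R^{V^S}$. For $\pi\in\Pi$, let $X_\pi$ be the set of all points in which $x_\pi$ is either zero or $\e_u+\e_v$ for an edge $uv$, and every other block is an arbitrary unit vector. Let $P'(G)$ be the convex hull of the sets $X_\pi$ and the points $(x(w),y(w))$ for all words $w$. This is a $0/1$ polytope with $N=O(n^{s+1+Jb})$ and $D=O(n^b)$.

\textit{Step 1.} We claim that $\xc(P'(G))=O\left(n^b(\alpha^2\log n)^{s+1}\right)$. An affine function $\ell$ nonnegative on $P'(G)$ is a sum of affine functions of the blocks. The set $X_\pi$ is a Cartesian product, so the restriction of $\ell$ to it is a sum of nonnegative functions of the blocks. Hence $O(n^b)$ indicator functions suffice for these restrictions.

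On the points of words, we subtract from the function of each block its minimum over the unit vectors. This brings $\ell$ to the form~\eqref{eqadm} with nonnegative $a_\pi,a_S$ and some real $\delta$. For an edge $uv$, take the two points of $X_\pi$ with $x_\pi=0$ and $x_\pi=\e_u+\e_v$, and with all other blocks at their minima. The values of $\ell$ at these points add up to $a_\pi(u)+a_\pi(v)-2\delta$, so~\eqref{eqedge} holds. If $\delta<0$, we add $-\delta$ to one of the $a_S$'s and replace $\delta$ by zero. In both cases, $\ell$ is $\alpha$-narrow on the points of words, and the claim follows from Lemmas~\ref{lemhash} and~\ref{lemlp}.

\textit{Step 2.} Let $U$ be an independent set of size $\alpha\geqslant2$, and put
$$\nu_\pi(x)=1-\sum_{v\in U}x_{\pi,v}+\sum_{v\notin U}x_{\pi,v}.$$
This function is nonnegative on $P'(G)$, it is at least one on $X_\pi$, and it vanishes at $x(w)$ for $w\in U^\Pi$. By~\eqref{eqpsi}, the function $d^2\sum_\pi\nu_\pi+\psi_g-d^2$ is nonnegative on $P'(G)$ and equals $f(g(\tau(w)))$ at the point of any word $w\in U^\Pi$. We add $\xi$ to it and use Lemmas~\ref{lemsdp} and~\ref{lempattern} to get
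$$\sxc(P'(G))\geqslant c\,\alpha^{s-d^q}/(\log n)^{d+1}-1.$$

\textit{Step 3.} Take $q=1$, $d=3$, and $\gamma=1/300$. Then $s=7$, $b=2$, $J=21$, and $N=O(n^{50})$. Up to logarithmic factors, the two cases of Theorem~\ref{thrHZ} give the upper bound $n^{2+16\gamma}$ and the lower bound $n^{4-4\gamma}$. Since $2-20\gamma>50/26$, the first assertion follows. With the parameters used for Theorem~\ref{thrmain}, we have $D\leqslant n^{\eps s}$, and the two bounds differ by a factor of at least $n^{(1-2\eps)s}$. This proves the second assertion because $\eps$ is arbitrary.
\end{proof}

Finally, let us compare Problem~\ref{prob1} with the matrix problem of~\cite{Shi}. If both the vertices and the facets of $P$ are given, then the slack matrix is available, and the question `is $\sxc(P)\leqslant k$?' lies in $\exists\R$. If only one description is given, Theorem~\ref{thrmain} and polarity show that this question is coNP-hard. So it does not lie in $\exists\R$ unless $\mathrm{coNP}\subset\exists\R$, and the same holds for $\xc$. As in the containment problem of Freund and Orlin~\cite{FO}, the difficulty comes from the missing description: the face that prevents a small formulation of $P(G)$ is as hard to detect as a large independent set. For this reason, our proof does not show that the PSD rank of an explicitly given $N\times N$ matrix is hard to approximate within a factor $N^{1-\eps}$, and we leave that question open.

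\end{document}
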